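\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\rd}{\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Var}{Var}

\title{Edge Universality of Long-Range Riesz Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ particles on the line, confined by a smooth uniformly convex potential and repelling each other through the Riesz kernel $r^{-s}/s$, where $0<|s|<1$. When the temperature at the edge is of order one, we prove that the extreme particles have a scaling limit that does not depend on the potential. This yields a two-parameter family of analogues of the Tracy--Widom laws, with outer tail exponent $(3-s)/2$. At all lower temperatures the edge fluctuations are Gaussian, with a universal covariance. In particular, we determine the fluctuation exponent and the limit law of the extreme particle of the harmonically confined Riesz gas at fixed temperature for $0<s<1$.
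\end{abstract}

\tableofcontents

\section{Introduction}

The Tracy--Widom laws describe the extreme particle of a gas with logarithmic repulsion. The logarithm is the member $s=0$ of the Riesz family of interactions, and it is natural to ask what replaces these laws for the other members. The Riesz gas is the probability measure
\begin{equation}\label{model}
\mu(\rd\lambda)=\frac1Ze^{-\beta_N\mathcal H(\lambda)}\rd\lambda,\qquad
\mathcal H(\lambda)=\sum_{i<j}g(\lambda_j-\lambda_i)+N\sum_iV(\lambda_i),\qquad g(r)=\frac{|r|^{-s}}{s},
\end{equation}
on the set $\lambda_1<\dots<\lambda_N$. We refer to \cite{Lew} for a survey. This paper treats the range $-1<s<1$, which lies between the one-dimensional Coulomb gas and the short-range gases.

The edge has been understood for two interactions. For $g(r)=-\log|r|$, the limit was found by Tracy and Widom \cite{TW} for $\beta=2$ and by Ram\'irez, Rider and Vir\'ag \cite{RRV} for all $\beta$. Its independence of $V$ for general $\beta$ is due to Bourgade, Erd\H os and Yau \cite{BEY}, Krishnapur, Rider and Vir\'ag \cite{KRV}, and Bekerman, Figalli and Guionnet \cite{BFG}. For $s=-1$ the interaction is linear in the ordered positions, and a different limit appears \cite{Bax,DKMSS,CGJ}. In both cases the existence of the limit comes from an exact solution.

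For other values of $s$ the question has been studied in physics, for quadratic $V$. The equilibrium density is given in \cite{Aga}. Kethepalli, Kulkarni, Kundu, Majumdar, Mukamel and Schehr \cite{Keth} computed the large deviations of the extreme particle. They observed numerically that its typical fluctuations are of order $N^{-\eta_s}$, with an exponent that is well predicted by the Hessian of the energy. To our knowledge, neither the order of these fluctuations nor the existence of a limit law has been proved for any $0<|s|<1$.

More is known in the bulk. There is a large deviation principle for the microscopic process \cite{LS}, and there are local laws \cite{PS}. On the circle, Boursier proved rigidity, decay of correlations and convergence of the microscopic process for $0<s<1$ \cite{Bou1,Bou2}, and Pei obtained displacement bounds for periodic gases \cite{Pei}. These results concern regions of positive density. At the edge the density vanishes. Moreover, for $s\ne0$ a dilation changes the temperature, so that the effective temperature varies with the distance from the edge.

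We prove three results. (1) If the effective temperature at the edge has a positive finite limit, the extreme particles converge to a process that is independent of $V$. (2) The first point of this process has tail exponent $(3-s)/2$, so each $s$ gives a different class of laws. (3) If the effective temperature tends to zero, at any rate, the fluctuations are Gaussian and again independent of $V$. We do not treat the remaining regime, in which the effective temperature diverges.

The guiding idea comes from \cite{BEY}. The Hessian of the energy generates a random walk on the labels, which carries the influence of one particle on another \cite{HS,NS}. It was discovered in \cite{BEY} that this walk leaves the edge quickly, a fact quantified there by Sobolev inequalities. As a result, rigidity of the distant particles determines the law of the individual extreme particles. We use this mechanism through a coupling of two Langevin dynamics, as in \cite{BEYY,LY}. Since no solvable reference model is available, it has to give the existence of the limit as well as its universality.

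The main difficulty is rigidity. The proof in \cite{BEY} uses the loop equation for the Stieltjes transform, which is special to the logarithm. We replace it by two maximum principles. The first concerns the gaps of the minimizer of $\mathcal H$, which solve a discretization of a fractional Laplace equation. Monotonicity in the gap variables is known for Dyson Brownian motion \cite{Tsai,AH}, and barrier arguments for particle systems are familiar from dislocation dynamics \cite{FIM}. The second concerns the partial sums of the displacements, and is a form of Siegmund duality \cite{Sie}. In the equation for the expected partial sums, the temperature enters as a source that is bounded in terms of inverse mean gaps. We have no a priori lower bound on these gaps. However, the required bound holds automatically at a point where the partial sums touch a barrier, and it is needed nowhere else.

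\medskip
\noindent{\it Convention.} Constants $c,C>0$ may depend on $s$, on $V$ and on the number $b_0$ in Theorem \ref{thm:rig}. We write $X\asymp Y$ if $c\le X/Y\le C$. Throughout, $N$ is large.

\section{Main results}

Fix $s$ with $0<|s|<1$ and set
\[
\alpha=\frac{1+s}2,\qquad p=\frac1{1+\alpha}=\frac2{3+s}\in\Big(\frac12,1\Big),\qquad \sigma=p-\frac12 .
\]
We will often use that $p\alpha=1-p$ and $p(s+2)=2-p$. We assume that
\begin{equation}\label{V}
V\in C^\infty(\R),\qquad \inf V''>0,\qquad |V'''(x)|\le C(1+|x|)^C .
\end{equation}
Then $\mathcal H$ is strictly convex on the ordered configurations. The repulsive force $f(r)=-g'(r)=r^{-s-1}$ diverges at zero, so the minimizer $\lambda^*$ has distinct coordinates. They will serve as the classical locations of the particles.

The equilibrium measure is the probability measure that minimizes $\frac12\iint g(x-y)\varrho(\rd x)\varrho(\rd y)+\int V\rd\varrho$. As we will see in Section \ref{sec:loc}, it has a density $((x-A)(B-x))^\alpha q(x)$ on an interval $[A,B]$, with $q$ smooth and positive. Define $c_V$ by $\varrho(x)\sim c_V(x-A)^\alpha$ as $x\downarrow A$. The \emph{edge length scale} and the \emph{effective inverse temperature at the edge} are
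\[
\ell_N=(p\,c_VN)^{-p},\qquad b_N=\beta_N\ell_N^{-s}.
\]
We state all results at the left edge. Those at the right edge follow by reflection.

\begin{theorem}[Classical locations]\label{thm:loc}
Uniformly in $1\le k<N$,
\begin{equation}\label{gaps}
\lambda^*_{k+1}-\lambda^*_k\asymp\ell_N\,\hat k^{\,p-1},\qquad \hat k=\min(k,N-k).
\end{equation}
There is a sequence $0=a_1<a_2<\dots$, depending only on $s$, such that $a_k\sim k^p$ and $(\lambda_k^*-\lambda_1^*)/\ell_N\to a_k$ for every fixed $k$.
\end{theorem}

The following is our main result. Convergence of sequences refers to finite-dimensional distributions and to all their moments.

\begin{theorem}[Edge universality for Riesz gases]\label{thm:main}
Let $0<|s|<1$, let $V$ satisfy \eqref{V}, and suppose that $b_N\to b_\infty\in(0,\infty]$.
\begin{enumerate}
\item[(i)] If $b_\infty<\infty$, then
\[
\big(\ell_N^{-1}(\lambda_k-\lambda_1^*)\big)_{k\ge1}\longrightarrow(\Lambda_k)_{k\ge1},
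\]
where the law of $\Lambda$ depends only on $s$ and $b_\infty$.
\item[(ii)] If $b_\infty=\infty$, then
\[
\big(b_N^{1/2}\ell_N^{-1}(\lambda_k-\lambda_k^*)\big)_{k\ge1}\longrightarrow(G_k)_{k\ge1},
\]
where $G$ is a centered Gaussian sequence whose law depends only on $s$, and $\Var G_k>0$ for all $k$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tail of the edge distribution]\label{thm:tail}
In case (i) there are $c,C>0$, depending on $s$ and $b_\infty$, such that for large $r$
\[
\exp\big(-Cr^{(3-s)/2}\big)\le\P(\Lambda_1\le-r)\le\exp\big(-cr^{(3-s)/2}\big).
\]
\end{theorem}

Thus $\Lambda_1$ is not Gaussian, and the laws obtained for different $s$ are not related by a shift and a dilation. The corresponding exponent for the Tracy--Widom laws is $3/2$.

Part (ii) answers the question of \cite{Keth} for $0<s<1$.

\begin{corollary}[Gaussian fluctuations]\label{cor}
Fix $\beta,J>0$.
\begin{enumerate}
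\item[(i)] Let $0<s<1$, and let $X_1<\dots<X_N$ have energy $\frac12\sum X_i^2+J\sum_{i<j}|X_i-X_j|^{-s}$ at inverse temperature $\beta$. Put $Y=N^{-1/(s+2)}X_N$. Then $N^{\eta_s}(Y-\E Y)$ converges to a nondegenerate Gaussian law, where
\[
\eta_s=\frac{s^2+5s+8}{2(s+2)(s+3)} .
\]
\item[(ii)] Let $-1<s<0$ and $\beta_N=\beta N^{-s}$, so that the effective temperature in the bulk is of order one. Then $N^{(4-s-s^2)/(6+2s)}(\lambda_1-\E\lambda_1)$ converges to a nondegenerate Gaussian law.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), the substitution $X=(sJN)^{1/(s+2)}\lambda$ gives \eqref{model} with $V(x)=x^2/2$ and $\beta_N$ proportional to $N^{-s/(s+2)}$. Hence $b_N$ is proportional to $N^{s(s+1)/((s+2)(s+3))}$. In (ii), $b_N$ is proportional to $N^{-s(1-p)}$. In both cases $b_N\to\infty$, and $\ell_Nb_N^{-1/2}$ has the stated order.
\end{proof}

The main input for Theorem \ref{thm:main} is a rigidity estimate for block averages.

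\begin{theorem}[Rigidity estimate]\label{thm:rig}
Suppose that $b_N\ge b_0>0$. For every $n\ge1$ and $1\le k\le N$,
\[
\Big\|\frac1k\sum_{i\le k}(\lambda_i-\lambda_i^*)\Big\|_{L^n(\mu)}\le C_n\,\ell_N\,b_N^{-1/2}\,k^{-\sigma}.
\]
\end{theorem}

Section \ref{sec:walk} introduces the random walk. In Section \ref{sec:univ} we deduce Theorem \ref{thm:main} from Theorems \ref{thm:loc} and \ref{thm:rig}. Theorems \ref{thm:rig} and \ref{thm:tail} are proved in Section \ref{sec:rig}. The proof of Theorem \ref{thm:loc}, in Section \ref{sec:loc} and Appendix \ref{app}, is deterministic and does not use the other sections.

\section{The random walk at the edge}\label{sec:walk}

\subsection{Rescaling}

Let $x_i=(\lambda_i-\lambda_1^*)/\ell_N$ and $b=b_N$. In these coordinates $\mu$ is proportional to $e^{-bH}\rd x$, where
\[
H(x)=\sum_{i<j}g(x_j-x_i)+\sum_iW(x_i),\qquad W(x)=N\ell_N^sV(\lambda_1^*+\ell_Nx).
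\]
We denote the minimizer of $H$ by $\gamma$ and put $u=x-\gamma$. For a vector $v$ we write
\[
v_{ij}=v_j-v_i,\qquad S_k(v)=\sum_{i\le k}v_i,\qquad S_0(v)=0,\qquad \bar v_k=S_k(v)/k .
\]
With $\omega=N^{p-1}$, we have
\begin{equation}\label{W}
W''\ge c\omega,\qquad \omega_i:=W''(\gamma_i)\le C\omega,\qquad |W'''(x)|\le CN^{-1}(1+N^{-p}|x|)^C.
\end{equation}
From \eqref{gaps} we get
\begin{equation}\label{gam}
c(j-i)j^{p-1}\le\gamma_{ij}\le C(j-i)^p,\qquad i<j.
\end{equation}

To avoid collisions, in Sections \ref{sec:walk}--\ref{sec:rig} we replace $g(r)$ by $g(r)+\varepsilon r^{-2}$, and modify $f$, $H$, $\mu$ and $\gamma$ accordingly. For fixed $N$, as $\varepsilon\to0$, the minimizer converges, and the measure converges in total variation and with all moments. All bounds below are uniform in $0<\varepsilon\le\varepsilon_0(N,\beta_N,V)$, so it suffices to prove the theorems for the modified model with $\varepsilon$ arbitrarily small. We keep the normalization $\gamma_1=0$.

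After this modification, integration by parts produces no boundary terms. Moreover, $H$ tends to infinity at the boundary of the set of ordered configurations and at infinity, and $\E|\nabla H|^2<\infty$. Cutoff functions of $H/n$ then show that the boundary has zero capacity. Hence the equation
\begin{equation}\label{sde}
\rd x_i=-\partial_iH(x)\,\rd t+\sqrt{2/b}\;\rd B_i,
\end{equation}
started from $\mu$, has a global solution, which is stationary and reversible \cite{FOT}.

\subsection{Monotone jump rates}

We call nonnegative rates $(c_{ij})_{i<j}$ \emph{monotone} if they are nondecreasing in $i$ and nonincreasing in $j$. For two ordered configurations define
\[
c_{ij}(x,y)=\int_0^1g''\big(tx_{ij}+(1-t)y_{ij}\big)\rd t .
\]
These rates are monotone because $g''$ is decreasing. They satisfy
\begin{equation}\label{rates}
f(y_{ij})-f(x_{ij})=c_{ij}(x,y)(x_{ij}-y_{ij}),\qquad c_{ij}(x,y)\ge(s+1)\max(x_{ij},y_{ij})^{-s-2}.
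\end{equation}
Given rates and a vector $v$, the flux between two adjacent blocks of labels is
\[
\Phi(h,k,l)=\sum_{h<i\le k<j\le l}c_{ij}v_{ij}.
\]
For monotone rates, the flux acts on the partial sums of $v$ as the generator of a random walk without drift.

\begin{lemma}\label{lem:dual}
Let the rates be monotone and $0\le h<k<l$. There are numbers $q_j\ge0$, depending only on the rates and on $h,k,l$, such that for every $v$ and every $\theta\in\R$,
\begin{equation}\label{dual}
\Phi(h,k,l)=\sum_{h\le j\le l,\ j\ne k}q_j\big[S_j(v)-S_k(v)-\theta(j-k)\big].
\end{equation}
Moreover $q_h=\sum_{k<j\le l}c_{h+1,j}$, and $\sum_{j>K}q_j=\sum_{h<i\le k}c_{i,K+1}$ for $k\le K<l$.
\end{lemma}

\begin{proof}
Subtracting a constant from $v$ does not change $\Phi$, so we may take $\theta=0$. Put $d_i=\sum_{k<j\le l}c_{ij}$ for $h<i\le k$, put $d_j=\sum_{h<i\le k}c_{ij}$ for $k<j\le l$, and let $d_h=d_{l+1}=0$. Then $\Phi=\sum_{j>k}d_jv_j-\sum_{i\le k}d_iv_i$. Summation by parts gives \eqref{dual} with $q_j=d_{j+1}-d_j$ for $j<k$ and $q_j=d_j-d_{j+1}$ for $j>k$. These numbers are nonnegative by monotonicity.
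\end{proof}

Block averages also control the force exerted by distant particles.

\begin{lemma}\label{lem:far}
Let $x=\gamma+u$ be ordered, and suppose that $|\bar u_j|\le L_0$ and $|\bar v_j|\le L$ for all $j$. If $M\ge C(i+(iL_0)^{1/p})$, then
\[
\Big|\sum_{j>M}c_{ij}(x,\gamma)v_{ij}\Big|\le C\,iL\,M^{p-1}.
\]
\end{lemma}

\begin{proof}
We have $|u_i|\le2iL_0$ and $|v_i|\le 2iL$. For $j>M$, the ordering and \eqref{gam} give $x_{ij}\ge\bar x_j-x_i\ge cj^p$. Thus $c_{ij}\le Cj^{p-2}$, which bounds the terms containing $v_i$. With $c_{i,N+1}=0$, the other terms add up to $\sum_{j>M}(c_{ij}-c_{i,j+1})(S_j(v)-S_M(v))$. By monotonicity, this is at most $2L(Mc_{i,M+1}+\sum_{j>M}c_{ij})\le CLM^{p-1}$ in absolute value.
\end{proof}

\subsection{A Sobolev-type inequality}

The next bound expresses the transience of the walk. Let $\mathcal E_x(v)=\langle v,\nabla^2H(x)v\rangle$.

\begin{lemma}\label{lem:sob}
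For every ordered $x$, every $v$ and $1\le k\le N$,
\begin{align}
|\bar v_k|&\le C\Big(N^{-p/2}+\sum_{n\in\{2k,4k,8k,\dots\},\ n\le N}n^{-1}x_{1n}^{(s+2)/2}\Big)\mathcal E_x(v)^{1/2},\label{sob1}\\
|v_1-\bar v_k|&\le Ck^{-1/2}x_{1k}^{(s+2)/2}\,\mathcal E_x(v)^{1/2}.\label{sob2}
\end{align}
For $x=\gamma$, the factor in parentheses is at most $Ck^{-p/2}$.
\end{lemma}

\begin{proof}
For every $n$ we have $\sum_{i<j\le n}v_{ij}^2\le Cx_{1n}^{s+2}\mathcal E_x(v)$. The Schwarz inequality gives \eqref{sob2}, and also $|\bar v_{n/2}-\bar v_n|^2\le Cn^{-2}x_{1n}^{s+2}\mathcal E_x(v)$ for even $n$. For $n>N/2$, \eqref{W} gives $\bar v_n^2\le C\mathcal E_x(v)/(N\omega)$. Adding these estimates along the dyadic scales yields \eqref{sob1}. The last claim follows from \eqref{gam} and $p(s+2)=2-p$.
\end{proof}

\section{Edge universality: proof of Theorem \ref{thm:main}}\label{sec:univ}

Put $z=\sqrt b\,u$. By Theorem \ref{thm:rig},
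\begin{equation}\label{rigz}
\|\bar z_k\|_{L^n}\le C_nk^{-\sigma}.
\end{equation}
In particular, all moments of each $z_k$ are bounded. Consider two sequences of gases with the same $s$ and $b_\infty$, but with arbitrary potentials and with particle numbers $N,\widetilde N\to\infty$. A tilde refers to the second sequence. We will couple them so that
\begin{equation}\label{goal}
z_k-\tilde z_k\to0\quad\text{in probability, for every fixed }k.
\end{equation}
It follows that all subsequential limits coincide and are independent of $V$. Since $\gamma_k\to a_k$, this proves (i).

If $b_\infty<\infty$, we replace the unit of length $\ell_N$ by $(\beta_N/b_\infty)^{1/s}=\ell_N(1+o(1))$. Then $b=\tilde b=b_\infty$, and all previous estimates remain valid. We use the same $\varepsilon$ for both gases.

If $b_\infty=\infty$, we also allow either gas to be replaced by its harmonic approximation. This is the centered Gaussian vector $z$ with covariance $(\nabla^2H(\gamma))^{-1}$ and with dynamics $\rd z=-\nabla^2H(\gamma)z\,\rd t+\sqrt2\,\rd B$. It satisfies \eqref{rigz} by Lemma \ref{lem:sob}. Then \eqref{goal} shows that the limit is centered Gaussian. Its variances are positive because $(\nabla^2H(\gamma))^{-1}_{kk}\ge1/\partial_k^2H(\gamma)$, and $\partial_k^2H(\gamma)$ is bounded in $N$. Thus (ii) follows as well.

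\medskip
\noindent{\bf Step 1: good paths.} Run both stationary dynamics with the same Brownian motions $B_i$. Fix a large integer $K$ and let $T=K^4$. The Kipnis--Varadhan inequality \cite{KV} for a stationary reversible process states that
\[
\P\Big(\sup_{t\le T}|F(z(t))|\ge r\Big)\le\frac Cr\big(\E F^2+T\,\E|\nabla F|^2\big)^{1/2}.
\]
Take $F=\bar z_k^n$. By \eqref{rigz} and $2\sigma\le1$, the probability that $\sup_{t\le T}|\bar z_k(t)|\ge r$ is at most $C_nK^2(rk^\sigma)^{-n}$. We choose $n$ large and sum over $k$. With probability at least $1-C/K$, both systems then satisfy, for all $t\le T$,
\begin{equation}\label{good}
|\bar z_k(t)|\le K\quad\text{for all }k,\qquad|\bar z_k(t)|\le K^{-\sigma/2}\quad\text{for }k>K.
\end{equation}
From now on we work on this event.

\medskip
\noindent{\bf Step 2: the equation for the difference.} Fix $M$, large in terms of $K$. Below, $o(1)$ refers to $N,\widetilde N\to\infty$ with $K$ and $M$ fixed, and is uniform in $t\le T$ and over the event \eqref{good}. Since $\nabla H(\gamma)=0$, the drift of $S_k(z)$ equals
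\[
\sum_{i\le k<j}c_{ij}(x,\gamma)z_{ij}-\sqrt b\sum_{i\le k}\big(W'(x_i)-W'(\gamma_i)\big).
\]
By \eqref{W} and Lemma \ref{lem:far}, for $k\le K$ this is
\begin{equation}\label{drift}
\sum_{i\le k<j\le M}c_{ij}(x,\gamma)z_{ij}+O_K(M^{p-1})+o(1).
\end{equation}
For the harmonic approximation, \eqref{drift} holds with $c_{ij}(\gamma,\gamma)$.

If $b_\infty<\infty$, set $w=\sqrt b\,(x-\tilde x)$ and $c_{ij}=c_{ij}(x,\tilde x)$ on the labels up to $M$. By Theorem \ref{thm:loc}, $w=z-\tilde z+o(1)$. The sum in \eqref{drift} equals $\sqrt b\sum(f(\gamma_{ij})-f(x_{ij}))$, and $f(\gamma_{ij})-f(\tilde\gamma_{ij})=o(1)$.

If $b_\infty=\infty$, set $w=z-\tilde z$ and $c_{ij}=(s+1)a_{ij}^{-s-2}$. In this case \eqref{good} gives $x_j=a_j+o(1)$ for $j\le M$, so the rates in \eqref{drift} are $c_{ij}+o(1)$.

In both cases the noise cancels in $w$, and we obtain
\begin{equation}\label{eqw}
\frac{\rd}{\rd t}S_k(w)=\sum_{i\le k<j\le M}c_{ij}w_{ij}+R_k,\qquad k\le K,
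\end{equation}
with monotone rates and $|R_k|\le R:=C_KM^{p-1}+o(1)$. The position $x_{K+1}$ is at most the average of $x_{K+1},\dots,x_{2K}$, so \eqref{good} implies $x_{1,K+1}\le CK$, and similarly for $\tilde x$. By \eqref{rates}, $c_{1,K+1}\ge cK^{-3}$.

\medskip
\noindent{\bf Step 3: escape from the edge.} Let $\theta_0=3K^{-\sigma/2}$ and $\theta(t)=\max_{k\le K}|\bar w_k(t)|$. By \eqref{good}, $\theta(0)\le3K$ and $|\bar w_j|\le\theta_0$ for $K<j\le M$.

Suppose that $\theta>\theta_0$ at some time and that $\bar w_k=\theta$ for some $k\le K$. The case $\bar w_k=-\theta$ is symmetric. Then $S_j(w)\le\theta j$ for all $j\le M$. By Lemma \ref{lem:dual}, the sum in \eqref{eqw} equals
\[
\sum_jq_j\big(S_j(w)-\theta j\big)\le-(\theta-\theta_0)\sum_{j>K}q_j\le-(\theta-\theta_0)\,k\,c_{1,K+1}.
\]
Hence $\theta'\le-cK^{-3}(\theta-\theta_0)+R$ at almost every time at which $\theta>\theta_0$. Therefore
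\[
\theta(T)\le\theta_0+3Ke^{-cK}+CK^3R .
\]
At time $T$ both systems are still in equilibrium, and $|w_k(T)|\le2k\theta(T)$ for $k\le K$. We let $N,\widetilde N\to\infty$, then $M\to\infty$, and then $K\to\infty$. A diagonal choice of the couplings gives \eqref{goal}. \qed

\section{Rigidity of the particles}\label{sec:rig}

As in \cite{BEY}, we estimate the mean (accuracy) and the fluctuations around it (concentration) separately. We use three standard facts. Linear images of log-concave measures are log-concave (Pr\'ekopa's theorem, see \cite{BL}). A real random variable with a log-concave law satisfies $\|X\|_{L^n}\le C_n\|X\|_{L^1}$ \cite{Bor}. Finally, the Brascamp--Lieb inequality \cite{BL} states that, for $e\in\R^N$,
\begin{equation}\label{BL}
\Var\langle e,x\rangle\le b^{-1}\,\E\sup_{v\ne0}\frac{\langle e,v\rangle^2}{\mathcal E_x(v)}.
\end{equation}
In this section $m=\E x$, $v=\E u$, $S_k=S_k(v)$, and the flux $\Phi$ is formed with $v$ and the rates $c_{ij}=c_{ij}(m,\gamma)$.

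\subsection{Initial estimates}

\begin{lemma}\label{lem:init}
For $n=\lceil\log N\rceil$ and all $i$, we have $\|u_i\|_{L^{2n}}^2\le Cb^{-1}N^{1-p}\log N$.
\end{lemma}

\begin{proof}
Let $n\ge1$ be any integer. Since $\nabla H(\gamma)=0$,
\[
\sum_iu_i^{2n-1}\partial_iH=\sum_{i<j}c_{ij}(x,\gamma)u_{ij}\big(u_j^{2n-1}-u_i^{2n-1}\big)+\sum_iu_i^{2n-1}\big(W'(x_i)-W'(\gamma_i)\big)\ge c\omega\sum_iu_i^{2n}.
\]
Integration by parts gives $cb\omega\sum\E u_i^{2n}\le(2n-1)\sum\E u_i^{2n-2}$. By induction, $\sum\E u_i^{2n}\le N(Cn/(b\omega))^n$, and the claim follows.
\end{proof}

The mean repulsion between two particles exceeds the repulsion between their mean positions by
\[
J_{ij}=\E f(x_{ij})-f(m_{ij}).
\]

\begin{lemma}\label{lem:J}
For $i<j$ we have $0\le J_{ij}\le\dfrac{C}{b\,(j-i)\,m_{ij}}$.
\end{lemma}

\begin{proof}
The lower bound is Jensen's inequality. For $i<l<j$ and any real $t,t'$,
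\[
g''(x_{il})t^2+g''(x_{lj})t'^2\ge\tfrac12g''(x_{ij})(t+t')^2.
\]
Summing over $l$, we see that $H-\frac{j-i}2g(x_{ij})$ is convex. By Pr\'ekopa's theorem, $r=x_{ij}$ has a density $e^{-\Theta}$ on $(0,\infty)$, where $\Theta-\frac{b(j-i)}2g$ is convex. Integrating by parts,
\[
1\ge\E\big[(r-m_{ij})(\Theta'(r)-\Theta'(m_{ij}))\big]\ge\frac{b(j-i)}2\,\E\big[(r-m_{ij})(f(m_{ij})-f(r))\big].
\]
For $\nu>0$ and $t>0$ we have $t^{-\nu}-1+\nu(t-1)\le C_\nu(t-1)(1-t^{-\nu})$. Indeed, both sides are positive for $t\ne1$ and have the same order at $0$, $1$ and $\infty$. We apply this with $t=r/m_{ij}$ to the two powers $\nu=s+1$ and $\nu=3$ that make up $f$. Taking expectations, we get $m_{ij}J_{ij}\le C\,\E[(r-m_{ij})(f(m_{ij})-f(r))]$.
\end{proof}

Let $\Pi(h,k,l)=\sum_{h<i\le k<j\le l}J_{ij}$. The next lemma bounds this quantity at a point where the partial sums have a supporting line.

\begin{lemma}\label{lem:touch}
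Let $1\le k<l\le N$. Suppose that $S_j\ge S_k+\theta(j-k)$ for some $\theta$ and all $0\le j\le l$. Then
\[
\Pi(0,k,l)\le Cb^{-1}k^{1-p}\log(2k).
\]
\end{lemma}

\begin{proof}
Let $i\le k<j\le l$. The average of $v$ over the labels $k+1,\dots,j$ is at least $\theta$, and its average over $i,\dots,k$ is at most $\theta$. Since $m=\gamma+v$ is ordered, $m_{ij}$ is at least the difference of the averages of $\gamma$ over these two blocks. By \eqref{gam}, $m_{ij}\ge c(j-i)j^{p-1}$. Lemma \ref{lem:J} now gives
\[
\Pi(0,k,l)\le\frac Cb\sum_{i\le k<j}\frac{j^{1-p}}{(j-i)^2}\le\frac Cb\,k^{1-p}\log(2k).\qedhere
\]
\end{proof}

\subsection{Accuracy}

We sum the identities $\E\,\partial_iH(x)=\partial_iH(\gamma)=0$ over $k<i\le l$. By \eqref{rates}, $\E f(x_{ij})-f(\gamma_{ij})=J_{ij}-c_{ij}v_{ij}$. By \eqref{W} and Lemma \ref{lem:init},
\[
\E W'(x_i)-W'(\gamma_i)=\omega_iv_i+O(b^{-1}N^{-p}\log N).
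\]
Hence, for $0\le k<l\le N$,
\begin{equation}\label{bal}
\sum_{k<i\le l}\omega_iv_i=(\Pi-\Phi)(0,k,l)-(\Pi-\Phi)(k,l,N)+O\big(b^{-1}(l-k)N^{-p}\log N\big),
\end{equation}
where empty sums are zero. We also note that, by \eqref{W} and \eqref{gam},
\begin{equation}\label{TV}
\omega_l-\sum_{k<i<l}|\omega_{i+1}-\omega_i|\ge\omega\Big(c-C\Big(\frac{l-k}N\Big)^p\Big).
\end{equation}
We first treat the macroscopic scale.

\begin{lemma}\label{lem:macro}
For all $k$ we have $|S_k|\le Cb^{-1}N^{2-2p}\log N$.
\end{lemma}

\begin{proof}
Put $\Delta=C_1b^{-1}N^{2-2p}\log N$, with $C_1$ large. By reflection, it suffices to show that $S_l-S_k\le C\Delta$ for all $0\le k<l\le N$. We may assume that one of these differences exceeds $\Delta$. Choose $\theta>0$ such that
\[
\max_{k<l}\big(S_l-S_k-\theta(l-k)\big)=\Delta,
\]
and let $(k,l)$ attain the maximum. With $T_j=S_j-\theta j$, maximality gives $T_j\ge T_k$ for $j\le l$ and $T_j\le T_l$ for $j\ge k$. By Lemma \ref{lem:dual}, $\Phi(0,k,l)\ge0$ and $\Phi(k,l,N)\le0$. Lemma \ref{lem:touch} bounds $\Pi(0,k,l)$, and $\Pi(k,l,N)\ge0$. So the right side of \eqref{bal} is at most $Cb^{-1}N^{1-p}\log N=C\omega\Delta/C_1$.

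On the left side we write $v_i=\theta+T_i-T_{i-1}$ and sum by parts. Since $0\le T_i-T_k\le T_l-T_k=\Delta$ for $k\le i\le l$, we obtain from \eqref{TV}
\[
c\,\theta(l-k)+\Delta\Big(c-C\Big(\frac{l-k}N\Big)^p\Big)\le\frac{C\Delta}{C_1}.
\]
For large $C_1$ this forces $l-k\ge cN$, and then $\theta\le C\Delta/N$. Every difference of partial sums under consideration is therefore at most $\Delta+\theta N\le C\Delta$.
\end{proof}

\begin{proposition}\label{prop:acc}
For all $k$ we have $|S_k|\le Cb^{-1}k^{1-\sigma}$ and $m_{1k}\le Ck^p$.
\end{proposition}

\begin{proof}
Let $D=\max_j|S_j|/j^{1-\sigma}$, and suppose that $D>0$ and that the maximum is attained at $k$. By Lemma \ref{lem:init}, $D\le CN^{p/2}\sqrt{\log N}$. For $j\le N/2$, the number $m_j$ is at most the average of $m_{j+1},\dots,m_{2j}$. Since $m_1\ge-D$, we get
\begin{equation}\label{m1j}
m_{1j}\le C(j^p+D),\qquad j\le N/2.
\end{equation}
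For $j>N/2$, Lemma \ref{lem:init} gives $m_{1j}\le Cj^p$. It thus remains to prove that $D\le C/b$.

Fix $c_1\in(0,1/4)$ so small that the right side of \eqref{TV} is positive for blocks of length at most $c_1N$. If $k>c_1N$, the claim follows from Lemma \ref{lem:macro}, because $\sigma<2p-1$.

Let $k\le c_1N$, and let $\iota$ be the sign of $S_k$. By concavity,
\begin{equation}\label{tangent}
\iota S_j\le Dj^{1-\sigma}\le\iota S_k+(1-\sigma)Dk^{-\sigma}(j-k),\qquad0\le j\le N.
\end{equation}
We apply Lemma \ref{lem:dual} with this slope. All terms have the same sign, and we keep only the one with $j=0$:
\[
\iota\,\Phi(0,k,N)\le-\sigma Dk^{1-\sigma}\sum_{j>k}c_{1j}.
\]
Since $|S_j|\le|S_k|$ for $j\le k$, summation by parts and \eqref{TV} give $\iota\sum_{i\le k}\omega_iv_i\ge0$. Thus \eqref{bal} for the first $k$ labels yields
\[
\sigma Dk^{1-\sigma}\sum_{j>k}c_{1j}\le-\iota\,\Pi(0,k,N)+Cb^{-1}kN^{-p}\log N\le Cb^{-1}k^{1-p}\log(2k).
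\]
In the last step we used $\Pi\ge0$ if $\iota=1$. If $\iota=-1$, we used Lemma \ref{lem:touch}, whose hypothesis is \eqref{tangent}. Since $\sigma<2p-1$, we conclude that
\[
D\sum_{j>k}c_{1j}\le Cb^{-1}k^{p-1}.
\]

Let $n=\max(k,\lceil D^{1/p}\rceil)$, so that $n\le N/4$. By \eqref{rates} and \eqref{m1j}, the labels $n<j\le2n$ contribute at least $cn^{p-1}$ to the last sum. If $n=k$, we get $D\le C/b$. Otherwise $D>1$ and $D^{2-1/p}\le C/b$. As $2-1/p>0$ and $b\ge b_0$, both $b$ and $D$ are then bounded, and again $D\le C/b$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rig}}

By Proposition \ref{prop:acc} and log-concavity, $\E x_{1n}^{s+2}\le Cn^{2-p}$. Combining \eqref{BL} and \eqref{sob1}, we obtain $\Var\bar u_k\le Cb^{-1}k^{-p}$. We also have $|\E\bar u_k|\le Cb^{-1}k^{-\sigma}$ and $\sigma\le p/2$. This proves the theorem for $n=2$, and log-concavity extends it to all $n$. \qed

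\subsection{Proof of Theorem \ref{thm:tail}}

Constants may now depend on $b_\infty$. Note that $(3-s)/2=2-\alpha$. It suffices to prove both bounds for $x_1$, with constants independent of $N$, for each large $r$ and all $N\ge N_0(r)$.

\medskip
\noindent{\it Upper bound.} For $\theta\ge0$, let $\E^\theta$ refer to the measure proportional to $e^{-b\theta x_1}\mu$. It is log-concave, with the same Hessian. Put $t(\theta)=\E x_1-\E^\theta x_1$, so that $t(0)=0$ and $t'=b\Var^\theta x_1$.

The ordered configurations form a sublattice of $\R^N$, and $\partial_i\partial_jH\le0$ for $i\ne j$. By the FKG inequality for log-supermodular densities \cite{KR}, increasing functions are positively correlated under $\mu$. Hence $\E^\theta x_j\le\E x_j$, and $\E^\theta x_{1j}\le Cj^p+t$.

Let $k=\lceil(1+t)^{1/p}\rceil$. If $k\le N$, then \eqref{BL}, \eqref{sob1} and \eqref{sob2} give $t'\le Ck^{1-p}$. If $k>N$, the same bound follows from \eqref{BL} and $W''\ge c\omega$. Thus $t'\le C(1+t)^\alpha$, and $t\le C(1+\theta)^{1/(1-\alpha)}$. Integrating once more,
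\[
\log\E e^{-b\theta x_1}\le C(1+\theta)^{(2-\alpha)/(1-\alpha)}.
\]
Markov's inequality with $\theta=cr^{1-\alpha}$, for a small $c$, gives the upper bound.

\medskip
\noindent{\it Lower bound.} By Theorem \ref{thm:rig}, there is $L$ such that $\max_k|\bar u_k|\le L$ with probability at least $1/2$. On this event, move $x_1$ continuously to the left by a distance $r\ge L$. During the motion all block averages of $u$ are at most $2r$ in absolute value. By Lemma \ref{lem:far} with $M=\lceil Cr^{1/p}\rceil$,
\begin{align*}
-\partial_1H&=\sum_{j>1}\big(f(\gamma_{1j})-f(x_{1j})\big)-\big(W'(x_1)-W'(\gamma_1)\big)\\
&\le\sum_{1<j\le M}f(\gamma_{1j})+CrM^{p-1}+o(1)\le Cr^{1-\alpha}.
\end{align*}
The translation preserves Lebesgue measure and raises $H$ by at most $Cr^{2-\alpha}$. Therefore $\P(x_1\le L-r)\ge\frac12\exp(-Cr^{2-\alpha})$. \qed

\section{The classical locations: proof of Theorem \ref{thm:loc}}\label{sec:loc}

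We return to the unmodified kernel, so that $f(r)=r^{-s-1}$.

\subsection{The equation for the gaps}

Let $\chi(t)=f(t)-f(t+1)$. This function is decreasing, and $\chi(t)\ge(s+1)(t+1)^{-s-2}$. For an ordered configuration $x$ and a gap $y_k=x_{k+1}-x_k$, let $r_j$ be the distance from $x_j$ to $[x_k,x_{k+1}]$, and put
\[
\cN_k(x)=2-\sum_{j\ne k,k+1}\chi(r_j/y_k).
\]
Suppose that $x$ is a critical point of $\sum g(x_j-x_i)+\sum W(x_i)$, with $W''>0$. Subtracting the equations for $x_k$ and $x_{k+1}$, we find
\begin{equation}\label{gapeq}
\cN_k(x)=y_k^{s+2}\,W''(\xi_k)\quad\text{for some }\xi_k\in(x_k,x_{k+1}).
\end{equation}
The continuous counterpart of $\cN$ is
\[
\cL\varphi(x)=(s+1)\,\mathrm{p.v.}\!\int\frac{\varphi(x)-\varphi(w)}{|x-w|^{s+2}}\,\rd w=-(g*\varphi)''(x),
\]
a positive multiple of the fractional Laplacian $(-\partial_x^2)^\alpha$. The following comparison is proved in Appendix \ref{app}. Set
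\[
\delta=\frac{1-s}3,\qquad\nu=s+\frac32.
\]

\begin{lemma}\label{lem:cons}
Let $\varphi$ be continuous, positive on a bounded open interval and zero outside it. Suppose that $\varphi$ is positive and $C^2$ on $[\xi-R,\xi+R]$, that $R|\varphi'|+R^2|\varphi''|\le C_0\varphi$ there, and that $\varphi(w)\le C_0\varphi(\xi)(1+|w-\xi|/R)^\nu$ for all $w$. Let $(\zeta_n)$ be a maximal sequence in the support of $\varphi$ with $\int_{\zeta_n}^{\zeta_{n+1}}\varphi=1$ and $\zeta_0\le\xi\le\zeta_1$. If $\kappa=R\varphi(\xi)$ is large enough in terms of $s$ and $C_0$, then
\[
\big|(\zeta_1-\zeta_0)^{-s-2}\cN_0(\zeta)-\cL\varphi(\xi)\big|\le C(s,C_0)\,\kappa^{-\delta}\varphi(\xi)R^{-s-1}.
\]
\end{lemma}

\subsection{Barriers}

Let $I$ be a compact interval and $R(x)=\operatorname{dist}(x,\partial I)$. Let $\rho$ vanish outside $I$, be $C^2$ in its interior, and satisfy there
\begin{equation}\label{rho}
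C_0^{-1}R^\alpha\le\rho\le C_0R^\alpha,\qquad R|\rho'|+R^2|\rho''|\le C_0\rho.
\end{equation}
Define $Q>0$ by $\alpha(1+Q\delta)=\nu$. For $\tau\ge1$ put
\[
\varphi^-=\rho\,\big(1+(\tau/\rho)^\delta\big)^{-Q},\qquad\varphi^+=\rho\,\big(1+(\tau/\rho)^\delta\big),
\]
extended by zero outside $I$.

\begin{proposition}\label{prop:bar}
Let $x$ satisfy \eqref{gapeq} with $W''>0$, and let $N$ and $\tau$ be large in terms of $s$ and $C_0$.
\begin{enumerate}
\item[(a)] If $I=[x_1,x_N]$ and $\cL\rho\le W''$ inside $I$, then $\int_{x_k}^{x_{k+1}}\varphi^-\le1$ for all $k$.
\item[(b)] If $I=[x_1-1,x_N+1]$ and $\cL\rho\ge W''$ inside $I$, then $\int_{x_k}^{x_{k+1}}\varphi^+\ge1$ for all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\varphi^\pm=\Psi_\pm(\rho)$ and $\eta=(1+(\rho/\tau)^\delta)^{-1}$. The function $\Psi_+$ is concave, with $\Psi_+'\ge1$. The derivative $\Psi_-'=(1-\eta)^Q(1+Q\delta\eta)$ increases from $0$ to $1$ as $\rho$ increases, so $\Psi_-$ is convex. Furthermore,
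\[
\Psi_+-\rho\Psi_+'=\delta\eta\varphi^+,\qquad\rho\Psi_-'-\Psi_-=Q\delta\eta\varphi^-.
\]
As in \cite{CC}, we apply the tangent line inequality for $\Psi_\pm$ under the integral defining $\cL$. We keep the remainder only for $w\notin I$, where $\rho(w)=0$. In cases (a) and (b) respectively, this gives
\begin{equation}\label{kato}
\cL\varphi^-\le W''-c\eta\varphi^-R^{-s-1},\qquad\cL\varphi^+\ge W''+c\eta\varphi^+R^{-s-1}.
\end{equation}

At each interior point $\xi$, both functions satisfy the derivative and growth conditions of Lemma \ref{lem:cons} with radius $R(\xi)/2$, uniformly in $\tau$. Let $\kappa=R\varphi^\pm$. If $\rho\le\tau$, then $\eta\ge1/2$. If $\rho>\tau$, then $\eta\ge\frac12(\tau/\rho)^\delta$ and $\kappa\ge c\rho$. Thus $\eta\kappa^\delta\ge c\min(\kappa,\tau)^\delta$. We can therefore fix $\kappa_1$ such that, whenever $\kappa,\tau\ge\kappa_1$, Lemma \ref{lem:cons} applies and its error is strictly smaller than the gain in \eqref{kato}.

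\smallskip
{\it Proof of (b).} Here $R\ge1$ on every gap, so $\kappa\ge c\tau^\delta\ge\kappa_1$. Let the $k$-th gap have the smallest $\varphi^+$-mass $t$, and suppose that $t<1$. Let $\zeta$ be the sequence of Lemma \ref{lem:cons} for $\varphi^+/t$, with $\zeta_0=x_k$ and $\zeta_1=x_{k+1}$. For each particle $x_{k+n}$, the point $\zeta_n$ exists and is at least as close to the gap. Hence $\cN_k(x)\ge\cN_0(\zeta)$. By \eqref{gapeq}, Lemma \ref{lem:cons} and \eqref{kato}, we get $W''(\xi_k)>W''(\xi_k)/t$, a contradiction.

\smallskip
{\it Proof of (a).} The largest $\varphi^-$-mass of a gap is continuous in $\tau$ and tends to zero as $\tau\to\infty$. It suffices to show that it cannot equal $1$ when $\tau$ is large. Suppose that it does, and that the maximum is attained at the $k$-th gap. Define $\zeta$ as above, now for $\varphi^-$. For each $\zeta_n$, the particle $x_{k+n}$ exists and is at least as close to the gap. Hence $\cN_k(x)\le\cN_0(\zeta)$. If $\kappa(\xi_k)\ge\kappa_1$, then \eqref{gapeq}, Lemma \ref{lem:cons} and \eqref{kato} give $W''(\xi_k)<W''(\xi_k)$.

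Suppose now that $\kappa(\xi_k)<\kappa_1$. We may assume that $x_1=0$ and that $\xi_k$ lies in the left half of $I$. Define $r$ by $r^{\nu+1}=\tau^{Q\delta}$, and let $R_1=\min(\tau^{1/\alpha},|I|/2)$. Then
\begin{equation}\label{phim}
\varphi^-(w)\le Cr^{-1}(w/r)^\nu\ \text{ on }I,\qquad\varphi^-(w)\ge cr^{-1}(w/r)^\nu\ \text{ on }[0,R_1].
\end{equation}
We claim that $R_1/r$ is large. If $R_1=\tau^{1/\alpha}$, then $(R_1/r)^{\nu+1}=\tau^{1+1/\alpha}$. If $R_1=|I|/2$, we use $\cN_k(x)>0$. This gives $(N-2)\chi(|I|/y_k)\le2$, so $y_k\le C|I|N^{-1/(s+2)}$. Since the gap has mass $1$, \eqref{phim} implies $(R_1/r)^{\nu+1}\ge cN^{1/(s+2)}$. This proves the claim.

The function $\kappa$ is comparable to an increasing function of $R$. Hence $\kappa(\xi_k)<\kappa_1$ implies $\xi_k\le Cr$. The gap has mass $1$, so \eqref{phim} gives $y_k\ge cr$. No gap has larger mass, so $[0,R_1]$ contains at least $c(R_1/r)^{\nu+1}$ particles. Each of them, apart from $x_k$ and $x_{k+1}$, contributes at least $c(r/R_1)^{s+2}$ to the sum in $\cN_k$. Thus $\cN_k(x)\le2-c(R_1/r)^{1/2}<0$, which contradicts \eqref{gapeq}.
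\end{proof}

\subsection{Completion of the proof}

The Gegenbauer polynomials satisfy, on $(-1,1)$,
\begin{equation}\label{geg}
(-\partial_x^2)^\alpha\big[(1-x^2)_+^\alpha\,C_n^{(\alpha+1/2)}\big]=\frac{\Gamma(2\alpha+n+1)}{n!}\,C_n^{(\alpha+1/2)},
\end{equation}
see \cite{ABBM}. The Gegenbauer coefficients of a smooth function decay faster than any power of $n$, and each derivative of the polynomials grows at most polynomially in $n$. Hence, for every interval $I=[A,B]$, the equation $\cL\varrho_I=V''$ inside $I$ has a solution
\[
\varrho_I(x)=\big((x-A)(B-x)\big)_+^\alpha\,q_I(x),
\]
where $q_I$ is smooth on $I$ and depends continuously on $I$, together with its derivatives. By \eqref{geg} with $n=0$, a positive constant in place of $q_I$ gives a solution $\varrho_I^0$ of $\cL\varrho^0_I=\inf V''$. Since $\cL$ is negative at a negative global minimum, $\varrho_I\ge\varrho_I^0$. Thus $q_I\ge c$.

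A change $\lambda=\ell x$ of the unit of length turns $NV''$ into $W''(x)=N\ell^{s+2}V''(\ell x)$ and $N\varrho_I$ into $\rho(x)=N\ell\varrho_I(\ell x)$. It preserves the relation $\cL\rho=W''$.

\medskip
\noindent{\bf Step 1: the size of the configuration.} Let $I_N=[\lambda_1^*,\lambda_N^*]$ and $L=|I_N|$. In the unit $\ell=(NL^\alpha)^{-p}$, the density $N\varrho^0_{I_N}$ satisfies \eqref{rho}, and the interval has length $(NL^{s+2})^p$. If $L\ge1$, Proposition \ref{prop:bar}(a) gives $N\ge\int\varphi^-\ge cNL^{s+2}$. Hence $L\le C$.

Since $\sum V'(\lambda_i^*)=0$, the interval $I_N$ contains the minimum point of $V$, so it stays in a compact set. The equations for the two extreme particles give $N(V'(\lambda_N^*)-V'(\lambda_1^*))\ge2(N-1)L^{-s-1}$. Hence $L\ge c$.

\medskip
\noindent{\bf Step 2: the gaps.} In any unit $\ell\asymp N^{-p}$, we apply Proposition \ref{prop:bar}(a) to $N\varrho_{I_N}$, and part (b) to the analogous density on the enlarged interval, with a fixed large $\tau$. By Step 1, \eqref{rho} holds uniformly in $N$. Let $R$ be the distance to the nearer extreme particle. Then $\varphi^-\ge cR^\alpha$ for $R\ge1$, and $\varphi^+\le C(1+R)^\alpha$. It follows that all gaps are bounded, and that $y_k\asymp(1+R(x_k))^{-\alpha}$. Summing over the gaps, we get $1+R(x_k)\asymp\hat k^p$. This proves \eqref{gaps}.

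\medskip
\noindent{\bf Step 3: the equilibrium measure.} Suppose that $I_N\to I=[A,B]$ along a subsequence. Since $\varphi^\pm/\rho\to1$ as $\rho\to\infty$, the bounds of Step 2 show that the empirical measure of $\lambda^*$ converges to $\varrho_I$. Thus $\int\varrho_I=1$ and $\int V'\varrho_I=0$.

The function $U=g*\varrho_I+V$ is $C^1$, because $\varrho_I$ is H\"older continuous of order $\alpha>s$. Inside $I$ we have $U''=0$, and $\int U'\varrho_I=0$ by antisymmetry. So $U$ is constant on $I$. It is convex on each side of $I$, and is therefore minimal on $I$. These are the Euler--Lagrange conditions for the equilibrium measure. Away from the origin, the Fourier transform of $g$ is a positive multiple of $|\xi|^{s-1}$, so the energy is strictly convex on probability measures. Hence $\varrho_I$ is the equilibrium density. In particular $I$ is unique, and the whole sequence $I_N$ converges.

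\medskip
\noindent{\bf Step 4: the limit at the edge.} We now use the unit $\ell_N$ and put the origin at $\lambda_1^*$. By the definition of $\ell_N$, the two densities $\rho$ of Step 2 converge locally uniformly to $x_+^\alpha/p$ and $(x+1)_+^\alpha/p$. Let $a$ be a subsequential limit of the rescaled minimizers. Passing to the limit in Proposition \ref{prop:bar}, we get $a_{k+1}-a_k\sim pa_k^{-\alpha}$ as $k\to\infty$. We can also pass to the limit in \eqref{gapeq}, by \eqref{gaps} and $\sum j^{p-2}<\infty$. Since $W''\to0$, we obtain
\begin{equation}\label{alim}
a_1=0,\qquad a_{k+1}-a_k\sim pk^{p-1},\qquad\cN_k(a)=0\quad\text{for all }k\ge1.
\end{equation}

Let $a$ and $\tilde a$ be two different solutions of \eqref{alim}. The ratio of their $k$-th gaps tends to $1$ and is not identically $1$. After exchanging them if necessary, it attains a maximum larger than $1$ at some $k$. For this gap, $r_j/y_k\le\tilde r_j/\tilde y_k$ for all $j$, with strict inequality for large $j$. Hence $\cN_k(a)<\cN_k(\tilde a)$, a contradiction. So \eqref{alim} determines $a$, and it does not involve $V$. \qed

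\appendix
\section{Proof of Lemma \ref{lem:cons}}\label{app}

By translation and scaling we may assume that $\xi=0$ and $\zeta_1-\zeta_0=1$. Then $R\asymp\kappa$ and $\varphi(0)=1+O(1/\kappa)$. On $[-R,R]$ we have $\varphi\asymp1$, $|\varphi'|\le C/\kappa$ and $|\varphi''|\le C/\kappa^2$. Put $h=\lfloor\kappa^{2/3}\rfloor$ and
\[
E=h^{-s-2}+h^{1-s}\kappa^{-2}\asymp\kappa^{-s-1-\delta}.
\]
We have to show that $\cN_0(\zeta)=\cL\varphi(0)+O(E)$.

\medskip
\noindent{\bf Nearby points.} Let $r_n^+=\zeta_{n+1}-\zeta_1$ and $r_n^-=\zeta_0-\zeta_{-n}$. The inverse of the primitive of $\varphi$ has second derivative $O(1/\kappa)$ and third derivative $O(1/\kappa^2)$ in the relevant range. Hence, for $1\le n\le h$,
\begin{equation}\label{rn}
r_n^\pm=n+O(n^2/\kappa),\qquad r_n^++r_n^-=2n+O(n^3/\kappa^2).
\end{equation}
For $t\ge1/2$ we have $|\chi'(t)|\le Ct^{-s-3}$ and $|\chi''(t)|\le Ct^{-s-4}$. Taylor's formula gives $\chi(r_n^+)+\chi(r_n^-)=2\chi(n)+O(n^{-s}\kappa^{-2})$. The sum of the $\chi(n)$ telescopes, so
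\begin{equation}\label{near}
2-\sum_{n\le h}\big(\chi(r_n^+)+\chi(r_n^-)\big)=2f(h)+O(E)=(s+1)\int_{|w|>h}\frac{\varphi(0)}{|w|^{s+2}}\,\rd w+O(E).
\end{equation}

\noindent{\bf Distant points.} The number of points in an interval differs from its $\varphi$-mass by at most one, and $\chi$ is decreasing. Therefore
\[
\sum_{n>h}\chi(r_n^+)=\int_{\zeta_{h+1}}^\infty\chi(w-\zeta_1)\varphi(w)\,\rd w+O(h^{-s-2}).
\]
Here $\chi(w-\zeta_1)=(s+1)w^{-s-2}+O(w^{-s-3})$. Since $\nu<s+2$, the growth condition gives $\int_{h/2}^\infty\varphi(w)w^{-s-3}\rd w\le Ch^{-s-2}$. At the same cost we may move the lower limit of integration to $r_h^+$. Treating the left side in the same way, we get
\[
\sum_{\pm}\sum_{n>h}\chi(r_n^\pm)=(s+1)\sum_\pm\int_{r_h^\pm}^\infty\frac{\varphi(\pm w)}{w^{s+2}}\,\rd w+O(E).
\]
Between $h$ and $r_h^\pm$, the integrands equal $h^{-s-2}(1+O(h/\kappa))$. By \eqref{rn}, replacing both lower limits by $h$ changes the sum of the two integrals by $O(h^{1-s}\kappa^{-2})$. Subtracting from \eqref{near}, we obtain
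\[
\cN_0(\zeta)=(s+1)\int_{|w|>h}\frac{\varphi(0)-\varphi(w)}{|w|^{s+2}}\,\rd w+O(E).
\]
The principal value of the same integral over $|w|\le h$ is $O(h^{1-s}\kappa^{-2})$, by the bound on $\varphi''$. \qed

\begin{thebibliography}{99}

\bibitem{ABBM} G. Acosta, J. P. Borthagaray, O. Bruno, M. Maas, Regularity theory and high order numerical methods for the (1D)-fractional Laplacian. Math. Comp. 87 (2018).

\bibitem{Aga} S. Agarwal, A. Dhar, M. Kulkarni, A. Kundu, S. N. Majumdar, D. Mukamel, G. Schehr, Harmonically confined particles with long-range repulsive interactions. Phys. Rev. Lett. 123 (2019), 100603.

\bibitem{AH} A. Aggarwal, J. Huang, Strong characterization for the Airy line ensemble. arXiv:2308.11908.

\bibitem{Bax} R. J. Baxter, Statistical mechanics of a one-dimensional Coulomb system with a uniform charge background. Proc. Cambridge Philos. Soc. 59 (1963).

\bibitem{BFG} F. Bekerman, A. Figalli, A. Guionnet, Transport maps for $\beta$-matrix models and universality. Comm. Math. Phys. 338 (2015).

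\bibitem{Bor} C. Borell, Convex measures on locally convex spaces. Ark. Mat. 12 (1974).

\bibitem{BEY} P. Bourgade, L. Erd\H os, H.-T. Yau, Edge universality of beta ensembles. Comm. Math. Phys. 332 (2014).

\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices. Comm. Pure Appl. Math. 69 (2016).

\bibitem{Bou1} J. Boursier, Optimal local laws and CLT for the circular Riesz gas. Preprint (2021).

\bibitem{Bou2} J. Boursier, Decay of correlations and thermodynamic limit for the circular Riesz gas. arXiv:2209.00396.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. J. Funct. Anal. 22 (1976).

\bibitem{CGJ} D. Chafa\"i, D. Garc\'ia-Zelada, P. Jung, At the edge of a one-dimensional jellium. Bernoulli 28 (2022).

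\bibitem{CC} A. C\'ordoba, D. C\'ordoba, A pointwise estimate for fractionary derivatives with applications to partial differential equations. Proc. Natl. Acad. Sci. USA 100 (2003).

\bibitem{DKMSS} A. Dhar, A. Kundu, S. N. Majumdar, S. Sabhapandit, G. Schehr, Exact extremal statistics in the classical 1D Coulomb gas. Phys. Rev. Lett. 119 (2017), 060601.

\bibitem{FIM} N. Forcadel, C. Imbert, R. Monneau, Homogenization of some particle systems with two-body interactions and of the dislocation dynamics. Discrete Contin. Dyn. Syst. 23 (2009).

\bibitem{FOT} M. Fukushima, Y. Oshima, M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}. Second edition, de Gruyter, 2011.

\bibitem{HS} B. Helffer, J. Sj\"ostrand, On the correlation for Kac-like models in the convex case. J. Stat. Phys. 74 (1994).

\bibitem{KR} S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I. J. Multivariate Anal. 10 (1980).

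\bibitem{Keth} J. Kethepalli, M. Kulkarni, A. Kundu, S. N. Majumdar, D. Mukamel, G. Schehr, Edge fluctuations and third-order phase transition in harmonically confined long-range systems. J. Stat. Mech. (2022), 033203.

\bibitem{KV} C. Kipnis, S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. Comm. Math. Phys. 104 (1986).

\bibitem{KRV} M. Krishnapur, B. Rider, B. Vir\'ag, Universality of the stochastic Airy operator. Comm. Pure Appl. Math. 69 (2016).

\bibitem{LY} B. Landon, H.-T. Yau, Edge statistics of Dyson Brownian motion. arXiv:1712.03881.

\bibitem{LS} T. Lebl\'e, S. Serfaty, Large deviation principle for empirical fields of log and Riesz gases. Invent. Math. 210 (2017).

\bibitem{Lew} M. Lewin, Coulomb and Riesz gases: the known and the unknown. J. Math. Phys. 63 (2022), 061101.

\bibitem{NS} A. Naddaf, T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field. Comm. Math. Phys. 183 (1997).

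\bibitem{Pei} Y. R. Pei, Uniform displacement bounds and Gibbs limits for periodic one-dimensional Riesz gases. arXiv:2609.28503.

\bibitem{PS} L. Peilen, S. Serfaty, Local laws and fluctuations for super-Coulombic Riesz gases. Preprint (2025).

\bibitem{RRV} J. A. Ram\'irez, B. Rider, B. Vir\'ag, Beta ensembles, stochastic Airy spectrum, and a diffusion. J. Amer. Math. Soc. 24 (2011).

\bibitem{Sie} D. Siegmund, The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes. Ann. Probab. 4 (1976).

\bibitem{TW} C. A. Tracy, H. Widom, Level-spacing distributions and the Airy kernel. Comm. Math. Phys. 159 (1994).

\bibitem{Tsai} L.-C. Tsai, Infinite dimensional stochastic differential equations for Dyson's model. Probab. Theory Related Fields 166 (2016).

\end{thebibliography}
\end{document}
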